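\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\title[Tournaments with the most Hamiltonian cycles]{The Tournaments with the Most Hamiltonian Cycles}
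\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Divoux and Wang showed that the maximum number of Hamiltonian cycles in a tournament on $n$ vertices is asymptotic to $\frac{\cosh1}{\cos1}(n-1)!/2^n$. We identify the maximizer. For large odd $n$ it is unique and equal to the cyclic regular tournament, which proves a conjecture of Wormald. For even $n$ the answer depends on the largest power $2^a$ dividing $n$. For large $n$, a tournament built from the Thue--Morse word is the unique maximizer if $3^a\le(c_*-\varepsilon)n$, and is not a maximizer if $3^a\ge(c_*+\varepsilon)n$, where $c_*=4.764\ldots$ is explicit. This determines the maximizer for all but $O(N^{0.37})$ of the orders $n\le N$. The same results hold for Hamiltonian paths.
\end{abstract}

\maketitle

\section{Introduction}

For a tournament $T$, let $C(T)$ and $P(T)$ count its directed Hamiltonian cycles and its directed Hamiltonian paths. Let $C(n)$ and $P(n)$ be the largest values these take on $n$ vertices. A random tournament shows that $C(n)\ge(n-1)!/2^n$ and $P(n)\ge n!/2^{n-1}$, as Szele \cite{Szele} observed in 1943. Alon \cite{Alon} proved that these bounds are tight up to a factor $O(n^{3/2})$, and Friedgut and Kahn \cite{FK} lowered the exponent to just below $5/4$. Adler, Alon, and Ross \cite{AAR} improved the lower bounds by a factor $e-o(1)$, and Wormald \cite{Wormald} raised this factor to $2.85588$ for infinitely many $n$. Recently Divoux and Wang \cite{DW}, using a trace inequality of Fang and Huang \cite{FH}, proved that
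\begin{equation}\label{eq:DW}
C(n)\sim\frac{\cosh1}{\cos1}\cdot\frac{(n-1)!}{2^n},\qquad P(n)\sim\frac{\cosh1}{\cos1}\cdot\frac{n!}{2^{n-1}}.
\end{equation}

For odd $n$, let $T_n$ be the tournament on $\Z/n\Z$ in which $u$ beats $u+1,\dots,u+\frac{n-1}2$. Alon \cite{Alon} suggested $T_n$ as a candidate for the maximum, and Wormald \cite[Conjecture 3]{Wormald} conjectured that $C(n)=C(T_n)$ for all large odd $n$, and likewise for paths. It is shown in \cite{DW} that $T_n$ attains \eqref{eq:DW}, and the exact question is left open there. Some lower bound on $n$ is needed, since the Paley tournament beats $T_7$. Our first result proves the conjecture, with uniqueness.

\begin{theorem}\label{thm:odd}
Let $n$ be odd and sufficiently large. Up to isomorphism, $T_n$ is the only tournament of order $n$ with $C(n)$ Hamiltonian cycles, and the only one with $P(n)$ Hamiltonian paths.
\end{theorem}

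For even $n$ we need a new construction. Given a word $s\in\{\pm1\}^n$, let $T(s)$ be the tournament on $\{1,\dots,n\}$ in which, for $x<y$, the vertex $x$ beats $y$ exactly when $s_x=s_y$. The \emph{Thue--Morse words} (see \cite{AS}) are
\[
\tau_0=(+),\qquad\tau_{r+1}=(\tau_r,-\tau_r),
\]
so that $\tau_2=({+}{-}{-}{+})$. A word has \emph{level} $r$ if it is a concatenation of copies of $\tau_r$ and $-\tau_r$. If $2^a$ is the largest power of two dividing $n$, put
\[
\Theta_n=T(\tau_a,-\tau_a,\tau_a,\dots,-\tau_a,\tau_a),
\]
with $n/2^a$ blocks. For odd $n$ this is isomorphic to $T_n$. For $n\equiv2\pmod4$ it is $T_{n/2}$ with every vertex replaced by a tournament on two vertices. Finally, let
\[
c_*=\left(\frac{32\,(36-\pi^2)\cos^31}{(\pi^2-4)\,|\cos3|}\right)^{1/2}=4.764\ldots.
\]

\begin{theorem}\label{thm:even}
Let $\varepsilon>0$, let $n$ be even and sufficiently large, and let $2^a$ be the largest power of two dividing $n$. The following hold both for Hamiltonian cycles and for Hamiltonian paths.
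\begin{enumerate}
\item[(i)] If $3^a\le(c_*-\varepsilon)n$, then $\Theta_n$ is the unique maximizer up to isomorphism.
\item[(ii)] If $3^a\ge(c_*+\varepsilon)n$, then $\Theta_n$ is not a maximizer.
\item[(iii)] If $1\le r\le a$ and $3^r\le(c_*-\varepsilon)n$, then every maximizer is isomorphic to $T(s)$ for a word $s$ of level $r$.
\end{enumerate}
\end{theorem}

The number of $n\le N$ with $3^a>4n$ is at most $\sum_a\min\{(3/2)^a,N/2^a\}=O(N^{1-\log_32})$. So the two theorems give $C(n)=C(\Theta_n)$ and $P(n)=P(\Theta_n)$ for all but $O(N^{0.37})$ values of $n\le N$. By (ii), these equalities fail for infinitely many $n$, including all large powers of two.

\subsection{Proof Outline}
We first expand the normalized count as an average of products $Ze^{-\cE}\Psi$. Here $Z$ is the determinant ratio of \cite{DW}, the quadratic form $\cE$ penalizes unequal degrees, and $\Psi$ is a sum over diagrams. The expansion refines the Gaussian method that \cite[Section 3]{DW} uses for McCullagh's permanent estimate \cite{McC}. We take from there the Gamma average, the Gaussian representation and the change of covariance. We remove short cycles by a determinant, as in Liu's identity \cite{Liu}.

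Next we show that one wrong degree costs a factor $1-\Omega(n^{-2})$, and that any departure from the circular structure of $T_n$ costs a factor $1-\Omega(n^{-3})$. The second statement is a stability version of the bound on $Z$. Both costs are far smaller than the natural size $1/n$ of $\Psi-1$, so $\Psi$ cannot be treated as an error term. Instead, we repair a supposed maximizer by reversing suitable edges, and check that $\Psi$ changes by less than we gain. This proves Theorem \ref{thm:odd}, and for even $n$ it reduces the problem to words of level $1$.

On words of level $r$, the count is governed by a quadratic form in the signs of the blocks. Usually this form forces neighboring blocks to pair up with opposite signs, which gives a word of level $r+1$. One family of diagrams, however, adds a term of three times the main frequency, and its relative size grows by a factor $9$ at each level. It makes the form indefinite when $3^r$ passes $c_*n$.

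\subsection{Further Directions}
For the sparse set of even orders not covered by Theorem \ref{thm:even}(i), we do not identify the maximizer. Part (iii) leaves $2^{O(n^{0.37})}$ candidates. We have also not made the lower bound on $n$ explicit, and it would be interesting to find the last odd order at which $T_n$ is beaten.

\subsection{Organization of this paper}
Section \ref{sec:prelim} lists the results we quote. Section \ref{sec:expansion} proves the expansion and Section \ref{sec:stability} the stability estimates. Section \ref{sec:degrees} shows that maximizers are nearly regular, and Section \ref{sec:odd} proves Theorem \ref{thm:odd}. Section \ref{sec:blocks} studies Thue--Morse blocks, and Section \ref{sec:even} proves Theorem \ref{thm:even}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We treat the two problems together. Fix one of them, put
\[
\Phi(T)=\frac{2^nC(T)}{(n-1)!}\qquad\text{or}\qquad\Phi(T)=\frac{2^{n-1}P(T)}{n!}
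\]
accordingly, and call $T$ \emph{extremal} if it maximizes $\Phi$ among tournaments of order $n$. Throughout, $n$ is large, $c$ and $C$ are positive absolute constants that may change from line to line, and $\tO$ hides powers of $\log n$.

The Seidel matrix $S$ of $T$ has $S_{xy}=-S_{yx}=1$ when $x$ beats $y$, and zero diagonal. We put
\[
K=S/n,\qquad\sigma=S\one,\qquad\delta=K\one,
\]
and call $\sigma_x$ the \emph{score} of $x$. We write $\norm\cdot$ for the operator norm, $\norm\cdot_F$ for the Frobenius norm, and $J_n=\one\one^T/n$. For a matrix $Q$, let $\cyc Q=\sum_\pi\prod_xQ_{x,\pi(x)}$, where $\pi$ runs over the permutations with one cycle. For a skew-symmetric $M$ with $\norm M<1$, let
\[
Z(M)=\det(I-M)\det(I+M^2)^{-1/2}.
\]

Let $U$ be the Seidel matrix of the transitive tournament, with $U_{xy}=1$ for $x<y$. Its eigenvectors are $(e^{i\theta x})_x$ with $e^{in\theta}=-1$, and the eigenvalues are $i\cot(\theta/2)$. \emph{Switching} means conjugating $S$ by a diagonal $\pm1$ matrix. The tournament $T(s)$ has Seidel matrix $(s_xs_yU_{xy})$, so it is a switching of the transitive tournament. We have $T(-s)=T(s)$, and the \emph{rotation} $s\mapsto(s_2,\dots,s_n,-s_1)$ preserves $T(s)$ up to isomorphism.

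A \emph{diamond} is a set of four vertices that does not induce a switching of a transitive tournament. A vertex that beats a cyclic triangle forms a diamond with it. Hence a tournament without diamonds can be switched to a transitive one with any chosen vertex as its source. This is well known; see \cite{BC,BBLZ}.

\subsection{Known results}
The first fact is due to Pick \cite{Pick} for the norm (see also \cite{GKLV}), and to Fang and Huang \cite{FH} for the traces. In this form it is \cite[Lemmas 2.5 and 7.2, Proposition 7.1]{DW}.

\begin{fact}\label{fact:trace}
Every tournament satisfies $\norm K\le\norm{U/n}\le2/\pi$ and $\tr(S^TS)^m\le\tr(U^TU)^m$ for all $m\ge1$. Moreover, $Z(K)\le Z(U/n)=\cosh1/\cos1+o(1)$.
\end{fact}

The next three statements are from \cite{DW}. Part (a) is established in the proof of Proposition 8.1 there, part (b) is a case of Proposition 4.1, and part (c) is Proposition 5.1.

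\begin{fact}\label{fact:DW}
\textup{(a)} If $C(T)\ge(n-1)!/2^n$, then $\norm\delta_2^2=O(\log n)$.

\textup{(b)} Let $Q$ be nonnegative, with entries $O(1/n)$, with row and column sums uniformly $1+o(1)$, and with second singular value at most $2/\pi+o(1)$. Then $Q$ can be made doubly stochastic by multiplying its rows and columns by factors that are uniformly $1+o(1)$.

\textup{(c)} If $J_n+B$ is doubly stochastic with entries $O(1/n)$, and $\norm B$ is bounded away from $1$ from below, then
\[
\frac{n^n\cyc(J_n+B)}{(n-1)!}=(1+o(1))\frac{\det(I-B)}{\det(I-B^TB)^{1/2}}.
\]
\end{fact}

For a symmetric matrix $\Omega$, let $\langle\cdot\rangle_\Omega$ be Gaussian expectation with covariance $\Omega$, defined on monomials by Wick's formula. We use two standard identities; for the first see \cite[Lemma 3.5]{DW}.

\begin{fact}\label{fact:gauss}
If $\Omega$ is a power series in $z$ with no constant term, then for every power series $f$ the following hold as formal series in $z$:
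\begin{align*}
\langle f(V)e^{-V^TV/2}\rangle_\Omega&=\det(I+\Omega)^{-1/2}\langle f(V)\rangle_{\Omega(I+\Omega)^{-1}},\\
\langle f(V)e^{\one^TV}\rangle_\Omega&=e^{\one^T\Omega\one/2}\langle f(V+\Omega\one)\rangle_\Omega.
\end{align*}
\end{fact}

\section{An expansion for the count}\label{sec:expansion}

In this section we approximate $\Phi(T)$ to very high accuracy. Let $M=zK$. Let $\langle\cdot\rangle$ be the Gaussian expectation for vectors $X,Y$ with
\[
\langle XX^T\rangle=\langle YY^T\rangle=M^2(I+M^2)^{-1},\qquad\langle XY^T\rangle=M(I+M^2)^{-1}.
\]
Put $G=M(I-M)^{-1}$ and
\begin{gather*}
\xi=(M^2+M)(I+M^2)^{-1}\one,\qquad\zeta=(M^2-M)(I+M^2)^{-1}\one,\\
\cE=-\one^TM^2(I+M^2)^{-1}\one=z^2\delta^T(I+M^2)^{-1}\delta.
\end{gather*}
With $N=\diag\big(1-(1+X_x)^{-1}(1+Y_x)^{-1}\big)$, define
\[
\cV(X,Y)=\sum_x\sum_{d\ge3}\frac{(-1)^{d-1}}d(X_x^d+Y_x^d)+\sum_{m\ge1}\frac{(-1)^{m-1}}m\tr(NG)^m.
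\]

Expand $\langle\exp\cV(X+\xi,Y+\zeta)\rangle$ by Wick's formula. Each term is a numerical coefficient times a sum over indices, and we draw that sum as a multigraph, called a \emph{diagram}. Each index in $\cV$ gives an \emph{inner vertex}, which is \emph{plain} if it comes from the first sum and \emph{cyclic} otherwise. The factors $G$ are \emph{cyclic edges}; they form disjoint directed cycles covering the cyclic vertices. Each Wick pair is a \emph{Gaussian edge}. Since $\xi_x=\sum_y\langle X_x(X_y+Y_y)\rangle$, and likewise for $\zeta_x$, we draw a factor $\xi_x$ or $\zeta_x$ as a Gaussian edge to a \emph{leaf}.

Every edge thus carries a matrix. The \emph{value} of a diagram is the sum, over all maps from its vertices to $\{1,\dots,n\}$, of the product of the entries on its edges. Inner vertices have degree $d_v\ge3$, and no two leaves are adjacent. The \emph{excess} is $j=\sum(d_v-2)$, summed over inner vertices. If there are $\ell$ leaves, then $j+\ell$ is even, and there are between $j/2$ and $3j$ edges. Let $\Psi_L$ be the sum of all terms of excess at most $L$, including $1$ for the empty diagram. Put $\theta_j=\sqrt{j/n}+\norm\delta_2$.

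\begin{proposition}\label{prop:expansion}
Let $n/z$ have the Gamma distribution with shape $n$ for cycles and shape $n+1$ for paths, and let $\cA$ be the event $|z-1|\le n^{-1/3}$. There is a constant $\delta_0>0$ such that, if $\norm\delta_2\le\delta_0$ and $2\le L\le\log^2n$, then
\[
\Phi(T)=\E\big[\one_\cA\,Z(M)e^{-\cE}\Psi_L\big]+O\big((C\theta_L)^{L+1}+e^{-n^{1/4}}\big).
\]
\end{proposition}

For a diagram, let $\ell_v$ be the number of leaves at the inner vertex $v$, and let $\ell'=\sum_v\max\{\ell_v-2,0\}$. Note that $\ell'\le\min\{j,\ell\}$.

\begin{lemma}\label{lem:diagram}
Let $z$ be complex with $|z|\le3/2$. The coefficients of the diagrams with excess $j\ge1$ and $\ell$ leaves have absolute values summing to at most $C^jj^{(j-\ell)/2}$. Such a diagram has value at most $C^jn^{-(j-\ell')/2}\norm\delta_2^\ell$ in modulus. Hence, if $\theta_j\le1$, the terms of excess $j$ sum to at most $(C\theta_j)^j$ in modulus.
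\end{lemma}

\begin{proof}
Consider the terms of $\exp\cV$ with $p$ plain vertices and $h$ factors $X$ or $Y$. Then $h=j+2p\le3j$. Since $\exp(\sum_mu^m/m)=1/(1-u)$, their coefficients have total modulus at most $C^h/p!$. There are at most $C^hh^{(h-\ell)/2}$ ways to choose $\ell$ leaves and pair the other factors. As $h^p/p!\le e^h$, the first claim follows.

We have $\norm M\le3/\pi<1$, so every edge matrix has the form $aM+MM_1M$ with $a$ and $\norm{M_1}$ bounded. The rows and columns of $M$ have norm $O(n^{-1/2})$, so the entries of the edge matrix are $O(1/n)$. Also $\norm\xi_2+\norm\zeta_2=O(\norm\delta_2)$. Split the factor $O(1/n)$ of each non-leaf edge equally between its ends. By H\"older's inequality, the vertex $v$ then contributes at most
\[
C^{d_v}n^{-(d_v-\ell_v)/2}\,n^{\max\{1-\ell_v/2,0\}}\norm\delta_2^{\ell_v}.
\]
The product of these bounds is the second claim. The third follows because $(j/n)^{(j-\ell')/2}\norm\delta_2^\ell\le\theta_j^j$.
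\end{proof}

A \emph{linear forest} is a set of vertex-disjoint directed paths. For a matrix $M$, let $\varphi_k(M)$ be the sum, over linear forests with $k$ edges, of the product of the entries of $M$ on those edges. Let $\langle\cdot\rangle_0$ have covariances $\langle XY^T\rangle_0=M$ and $\langle XX^T\rangle_0=\langle YY^T\rangle_0=0$. Then
\begin{equation}\label{eq:forest}
\sum_k\varphi_k(M)=\big\langle\det\big(\diag((1+X_x)(1+Y_x))-M\big)\big\rangle_0.
\end{equation}
Indeed, the determinant is $\sum_I\det(-M[I])\prod_{x\notin I}(1+X_x)(1+Y_x)$, where $M[I]$ is a principal submatrix. The first factor sums over covers of $I$ by cycles, with sign $-1$ for each cycle. The expectation of the second sums over systems of disjoint paths and cycles outside $I$. Every system containing a cycle therefore cancels.

\begin{lemma}\label{lem:formal}
As formal series in $z$,
\[
\sum_k\varphi_k(K)z^k=Z(M)e^{-\cE}\big\langle\exp\cV(X+\xi,Y+\zeta)\big\rangle.
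\]
\end{lemma}

\begin{proof}
The determinant in \eqref{eq:forest} equals $\det(I-M)\det(I+NG)\prod_x(1+X_x)(1+Y_x)$, which is
\[
\det(I-M)\exp\Big(\sum_x(X_x+Y_x)-\frac12\sum_x(X_x^2+Y_x^2)+\cV(X,Y)\Big).
\]
Apply the two identities of Fact \ref{fact:gauss} in turn, using $M^T=-M$. The first changes $\langle\cdot\rangle_0$ into $\langle\cdot\rangle$ and gives the factor $\det(I+M^2)^{-1/2}$. The second gives the factor $e^{-\cE}$ and the shift by $(\xi,\zeta)$.
\end{proof}

Large forests need a separate estimate.

\begin{lemma}\label{lem:tail}
Let $M$ be a real $n\times n$ matrix with entries at most $2/n$ in modulus, $\norm M\le2/\pi$, and $\norm{M\one}_2,\norm{M^T\one}_2\le1$. Then for all $k$,
\[
|\varphi_k(M)|\le e^{2n^{3/4}}\frac{n!}{(n-k)!\,n^k}\Big(\frac23\Big)^k.
\]
\end{lemma}

\begin{proof}
Take a singular value decomposition $M=O_1\Sigma O_2^T$ and a standard complex Gaussian vector $g$. Then $X=O_1\Sigma^{1/2}g$ and $Y=O_2\Sigma^{1/2}\bar g$ realize $\langle\cdot\rangle_0$. By \eqref{eq:forest}, $\varphi_k(M)$ is the expected coefficient of $w^{2k}$ in
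\[
p(w)=\det\big(\diag((1+wX_x)(1+wY_x))-w^2M\big).
\]
Row $x$ of this matrix has norm at most $\frac12|1+wX_x|^2+\frac12|1+wY_x|^2+2|w|^2n^{-1/2}$. Hadamard's inequality and AM--GM give $|p(w)|\le e^{n^{3/4}}(1+|w|^2Q/n)^n$, where
\[
Q=2\sqrt n+g^*\Sigma g+n^{-3/4}\big(|\one^TX|^2+|\one^TY|^2\big).
\]
We have $\E|\one^TX|^2=\one^T(MM^T)^{1/2}\one\le\sqrt n$, and the same bound holds for $Y$. So $Q-2\sqrt n$ is a positive semidefinite form in $g$ with norm at most $2/\pi+o(1)$ and trace $O(\sqrt n)$. Hence $\E e^{3Q/2}\le e^{C\sqrt n}$, and $\E Q^k\le k!\,(2/3)^ke^{C\sqrt n}$.

Choose $|w|$ so that the $k$th term of the binomial expansion of $(1+|w|^2Q/n)^n$ is the largest. Cauchy's estimate then bounds the coefficient of $w^{2k}$ by $e^{n^{3/4}}(n+1)\binom nk(Q/n)^k$. Take expectations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expansion}]
Give each edge $xy$ the weight $(1+S_{xy})/2$ and expand. A linear forest with $k<n$ edges lies in $(n-k-1)!$ Hamiltonian cycles and $(n-k)!$ Hamiltonian paths of the complete directed graph. So
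\[
\Phi(T)=\sum_{k<n}w_k\varphi_k(K),\qquad w_k=\E z^k,
\]
except that for cycles there is an extra term $n^n\cyc(K)/(n-1)!$. Splitting one vertex into a source and a sink writes $\cyc K$ as $\varphi_n$ of a matrix of order $n+1$. By Lemma \ref{lem:tail}, this term and all terms with $k>k_0:=\lfloor\delta_0n\rfloor$ contribute $O(e^{-cn})$ in total.

Let $a_k$ be the Taylor coefficients of $Z(M)e^{-\cE}\Psi_L$. On $|z|\le3/2$ the functions $Z(M)$ and $\cE$ are bounded, since $\norm K_F\le1$. A diagram of excess $j$ is divisible by $z^{\lceil j/2\rceil}$. For $\delta_0$ small, the bounds $(C\theta_j)^j$ decrease geometrically in the range $j\le2k_0$. Lemmas \ref{lem:diagram} and \ref{lem:formal} and Cauchy's estimate therefore give $|a_k|\le C(2/3)^k$ for all $k$, and
\[
|\varphi_k(K)-a_k|\le C(2/3)^k(C\theta_L)^{L+1}\qquad(k\le k_0).
\]
For $k\le2k_0$ we have $w_k\le(5/4)^k$. So we may replace $\varphi_k(K)$ by $a_k$ within the stated error. Finally, for $k\le k_0$,
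\[
\E[z^k\one_{\cA^c}]\le\big(w_{2k}\,\mathbb P(\cA^c)\big)^{1/2}\le(5/4)^ke^{-cn^{1/3}},
\]
and $\sum_{k>k_0}|a_k|z^k=O(e^{-cn})$ on $\cA$.
\end{proof}

From now on $z$ is real and $|z-1|\le n^{-1/3}$. All estimates are uniform in $z$.

\section{Stability}\label{sec:stability}

We now show that a tournament which nearly maximizes $Z$ and is nearly regular is close to a circular one. Let $\cI=\norm\sigma_2^2$ for odd $n$ and $\cI=\norm\sigma_2^2-n$ for even $n$. Scores have the parity of $n-1$, so $\cI\ge0$. Put
\[
\Delta=\norm{U/n}-\norm K\ge0,\qquad\cD=\Delta+\cI/n^2.
\]

Let $S^0$ be the matrix indexed by $\Z/n\Z$ whose $(u,v)$ entry is the sign of $\sin(2\pi(v-u)/n)$. The \emph{length} $\len(uv)$ of a pair is the distance between $2u$ and $2v$ in $\Z/n\Z$. Distinct vertices at length $0$ are \emph{antipodal}. Given a labeling of $T$ by $\Z/n\Z$, let $F$ be the set of pairs with $S_{uv}=-S^0_{uv}\ne0$, and let $W=\sum_{uv\in F}\len(uv)$. Only $O(t)$ pairs at a vertex have length at most $t$. Hence the degrees in $F$ have squares summing to $O(W)$, and $|F|=O(\sqrt{nW})$.

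We call $T$ \emph{circular} if some labeling has $F=\emptyset$. For odd $n$ this means $T\cong T_n$. For even $n$, only the antipodal pairs are free. List the pairs $\{u,u+n/2\}$ for $0\le u<n/2$ in order, give $u$ the sign $+$ and $u+n/2$ the sign $-$, and put the loser of each pair first. This shows that the circular tournaments are the $T(s)$ with $s$ of level $1$. In both cases a circular tournament has $\cD=0$ and $Z(M)=Z(zU/n)$.

\begin{proposition}\label{prop:stability}
Every tournament satisfies the following.
\begin{enumerate}
\item[(a)] $\log Z(zU/n)-\log Z(zK)\ge c\Delta$.
\item[(b)] $\sum_x|(K^k)_{xx}-((U/n)^k)_{11}|\le Ck^4\Delta$ for all $k\ge1$.
\item[(c)] Some labeling has $W\le Cn^3\cD$.
\end{enumerate}
\end{proposition}

Write $t(x,y)=\min\{|x-y|,n-|x-y|\}$.

\begin{lemma}\label{lem:back}
There are an ordering of the vertices and a word $s$ with the following property. Call a pair a \emph{back pair} if $T$ and $T(s)$ disagree on it, and let $d_x$ be the number of back pairs at $x$. Then
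\[
\sum_{\text{back pairs}}t(x,y)+\sum_xd_x^2\le Cn^3\Delta.
\]
Moreover, $T$ has at most $Cn^4\Delta$ diamonds.
\end{lemma}

\begin{proof}
Let $f$ be a complex unit vector with $\norm S=f^*(-iS)f=2\sum_{x<y}S_{xy}\im(\bar f_xf_y)$. After switching and reordering, we may assume $0\le\arg f_1\le\dots\le\arg f_n<\pi$. The switching defines $s$. Now $\im(\bar f_xf_y)\ge0$ for all $x<y$, and
\[
\norm S=f^*(-iU)f-4\sum_{\text{back pairs }x<y}\im(\bar f_xf_y).
\]
The top eigenvalue of $-iU$ exceeds the next by at least $cn$, and its eigenvector is $f^0=(e^{i\pi x/n}/\sqrt n)_x$. Multiply $f^0$ by a phase so that $(f^0)^*f\ge0$, and put $g=f-f^0$. Then
\begin{equation}\label{eq:gap}
n\Delta\ge cn\norm g_2^2+4\sum_{\text{back pairs }x<y}\im(\bar f_xf_y).
\end{equation}
Let $x<y$ and $t=t(x,y)$. We have $\im(\bar f^0_xf^0_y)\ge2t/n^2$. If $|g_x|$ and $|g_y|$ are at most $t/(3n^{3/2})$, it follows that $\im(\bar f_xf_y)\ge t/n^2$. The sum of $t$ over all other pairs is at most $C\sum_xn^3|g_x|^2$. So \eqref{eq:gap} bounds the sum of $t$ over back pairs. The bound on $\sum d_x^2$ follows, since at most two vertices lie at each distance from $x$.

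Every diamond contains a back pair. If it contains exactly one, then its other two vertices lie on different arcs of the cyclic order between the ends of that pair. Otherwise the pair would be consecutive after a rotation, and reversing a consecutive pair preserves transitivity. Such diamonds number at most $n\sum t(x,y)$. Those with two or more back pairs number at most $n\sum d_x^2+(\sum d_x)^2\le2n\sum d_x^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stability}]
(a) Let $\pm i\lambda_1,\pm i\lambda_2,\dots$ be the eigenvalues of $K$, with $\lambda_1$ largest, and let $p_m=\sum_j\lambda_j^{2m}$. A superscript $0$ refers to $U/n$. We have $\log Z(zK)=2\sum_{m\text{ odd}}z^{2m}p_m/m$, and $p_m\le p_m^0$ by Fact \ref{fact:trace}. So it suffices to find a bounded odd $m$ with $p_m^0-p_m\ge c\Delta$.

Consider
\[
q(w)=\prod_j(1-w\lambda_j^2)=\sum_k(-w)^kn^{-2k}\sum_{|I|=2k}\det S[I].
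\]
If $I$ contains no diamond, then $\det S[I]=\det U[I]$. Otherwise both determinants are at most $(2k)^k$, by Hadamard's inequality. At most $C\Delta n^{2k}/(2k-4)!$ sets of size $2k$ contain a diamond. Hence $|q-q^0|\le C\Delta$ on $|w|\le10$.

On this disc $q^0(w)\to\cos\sqrt w$, which has one zero inside and none on the boundary. Suppose $\Delta\le\Delta_0$, for a small constant $\Delta_0$. Then $q$ also has exactly one zero in the disc, and $\log(q/q^0)=O(\Delta)$ on its boundary. By the residue theorem,
\[
\frac1{2\pi i}\oint_{|w|=10}w^{-m}\frac{q'(w)}{q(w)}\,dw=\lambda_1^{2m}-p_m.
\]
Subtract the same formula for $q^0$ and integrate by parts. Since $\lambda_1^2\ge1/3$, this gives
\[
p_m^0-p_m\ge(\lambda_1^0)^{2m}-\lambda_1^{2m}-Cm10^{-m}\Delta\ge m(3^{-m}-C10^{-m})\Delta,
\]
and a large fixed $m$ works. If $\Delta>\Delta_0$, then $p_m\le(\lambda_1^0-\Delta_0)^{2m-2}$ and $p_m^0\ge(\lambda_1^0)^{2m}$, so again a large fixed $m$ works.

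(b) Group the closed walks counted by $(S^k)_{xx}$ according to their vertex set $I$. Their total weight is invariant under switching. If $I$ contains no diamond, this weight therefore depends only on $|I|$, and is the same as for $U$. At most $Ck^4\Delta n^k$ closed walks of length $k$ have a diamond in their vertex set.

(c) Take $s$ from Lemma \ref{lem:back}, and let $\sigma'$ be the scores of $T(s)$. Put $\varsigma_x=\max\{|\sigma_x'|-1,0\}$. Since $|\sigma_x'-\sigma_x|\le2d_x$, we have $\sum\varsigma_x^2\le C(\cI+n^3\Delta)$. Place $x$ at the point $x$ of $\Z/2n\Z$ if $s_x=1$, and at $x+n$ otherwise. In $T(s)$, each vertex beats exactly those that follow it by less than half a turn. Label the vertices by $\Z/n\Z$ in this circular order. Then $u$ beats the next $(n-1+\sigma_u')/2$ vertices in $T(s)$.

A pair of $F$ is either a back pair or a pair on which $T(s)$ is opposite to $S^0$. A pair $\{u,u+i\}$ of the second kind, with $0<i<n/2$, has $0<n-2i\le\varsigma_u$. So these pairs have total length at most $\sum\varsigma_u^2$. For a back pair $xy$, the two points lie within $t(x,y)$ of being equal or opposite. Hence the labels differ by a number within $t(x,y)$ of $0$ or of $(n-1+\sigma_x')/2$, and the length is at most $2t(x,y)+\varsigma_x+2$. The total length of the back pairs is therefore at most $Cn^3\Delta+\sum d_x\varsigma_x\le C(\cI+n^3\Delta)$.
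\end{proof}

\section{Extremal tournaments are nearly regular}\label{sec:degrees}

The goal of this section is the following first approximation.

\begin{proposition}\label{prop:rough}
If $T$ is extremal, then $\cD+\norm{K\delta}_2^2=\tO(n^{-2})$.
\end{proposition}

We must first check that Proposition \ref{prop:expansion} applies.

\begin{lemma}\label{lem:apriori}
If $T$ is extremal, then $\norm\delta_2=o(1)$.
\end{lemma}

\begin{proof}
We prove this for every $T$ with $C(T)\ge(\cosh1/\cos1-o(1))(n-1)!/2^n$. By \eqref{eq:DW}, that covers cycles. If $T$ maximizes paths, add a vertex with random adjacencies. Some outcome has at least $P(T)/4$ Hamiltonian cycles, so the statement applies to it, and deleting the new vertex changes $\norm\delta_2$ by $o(1)$.

The matrix $Q_0=J_n+K$ is nonnegative, with row sums $1+\delta_x$ and column sums $1-\delta_x$, and $\cyc Q_0=(2/n)^nC(T)$. By Fact \ref{fact:DW}(a), the set $A=\{x:|\delta_x|>0.9\}$ has size $O(\log n)$. Add $1/(10n)$ to every entry of row $x$ if $\delta_x<-0.9$, and of column $x$ if $\delta_x>0.9$. The resulting matrix $Q$ has row and column sums $r_x,c_x\in[1/10,3]$. We have $r_xc_x\le0.41$ for $x\in A$, and $r_xc_x\le1-\delta_x^2+|A|/(5n)+o(1/n)$ for $x\notin A$. As $0.41e^{1/5}<e^{-1/2}$,
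\begin{equation}\label{eq:rc}
\prod_xr_xc_x\le(1+o(1))e^{-\norm\delta_2^2/2}.
\end{equation}

Let $Q'=(Q_{xy}/(r_xc_y))$. Since $\norm{r-\one}_2^2+\norm{c-\one}_2^2=O(\log n)$, its row and column sums are $1+o(1)$, and $\norm{Q'-Q_0}_F=o(1)$. By Fact \ref{fact:DW}(b), we can write $Q_{xy}=a_xD_{xy}b_y$ with $D=J_n+B$ doubly stochastic, $D_{xy}=O(1/n)$, $\norm{B-K}_F=o(1)$ and $\tr B=o(1)$. Fact \ref{fact:DW}(c) and the power series for $\log\det$ now give $n^n\cyc(D)/(n-1)!=Z(K)+o(1)$.

By AM--GM, $r_x\ge a_x\prod_yb_y^{D_{xy}}$. So $\prod_xa_xb_x\le\prod_xr_x$, and likewise $\prod_xa_xb_x\le\prod_xc_x$. As $\cyc Q_0\le\cyc Q=\cyc D\cdot\prod_xa_xb_x$, we obtain from \eqref{eq:rc} that
\[
\frac{2^nC(T)}{(n-1)!}\le(Z(K)+o(1))\,e^{-\norm\delta_2^2/4}.
\]
Fact \ref{fact:trace} completes the proof.
\end{proof}

We next record three formulas, valid when $\norm\delta_2=O(n^{-1/2})$. In that case $\Psi_L=1+O(1/n)$ by Lemma \ref{lem:diagram}, and the error in Proposition \ref{prop:expansion} with $L=7$ is $O(n^{-4})$. First, with $y=K\delta$,
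\begin{equation}\label{eq:E}
\cE=z^2\norm\delta_2^2+z^4y^T(I+z^2K^2)^{-1}y,
\end{equation}
and the second term lies between $z^4\norm y_2^2$ and $2z^4\norm y_2^2$.

Second, every edge matrix is a power series in $zK$ with coefficients $0$ and $\pm1$. Truncate these series at degree $\log^2n$, and replace each edge by a path of the corresponding length. This gives
\begin{equation}\label{eq:sub}
\Psi_7=1+\sum_Hc_H\,n^{-(j+\ell)/2}\,t(H)+O(n^{-4}).
\end{equation}
Here $H$ runs over $\tO(1)$ directed multigraphs of size $\tO(1)$, each a subdivision of a diagram with excess $j\le7$ and $\ell$ leaves. The coefficients $c_H=O(1)$ do not depend on $T$. The number $t(H)$ is an average over all maps of the non-leaf vertices of $H$ into $T$. The quantity averaged is the product of an entry of $S$ for each non-leaf edge and, for each leaf, the score of its neighbor.

Third, a term with $j+\ell=2$ either has no leaves or is a \emph{tadpole}, that is, a cycle with a pendant path. Up to its coefficient, a tadpole contributes
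\begin{equation}\label{eq:tadpole}
\sum_x(K^k)_{xx}(K^i\one)_x=((U/n)^k)_{11}\,\one^TK^i\one+\tO(\Delta\norm\delta_\infty)
\end{equation}
for some $i,k\ge1$, by Proposition \ref{prop:stability}(b). Note that $|((U/n)^k)_{11}|\le1/n$. Also $\one^TK^i\one$ is $0$ for odd $i$, is $-\norm\delta_2^2$ for $i=2$, and is $y^TK^{i-4}y$ for $i\ge4$.

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Let $T^\circ=T_n$ if $n$ is odd. If $n$ is even, let $T^\circ$ be circular, with the pair $\{u,u+n/2\}$ oriented according to the parity of $u$ for $0\le u<n/2$. The scores of $T^\circ$ have bounded sums over intervals, so $\norm{K\delta}_2^2=O(n^{-3})$ for $T^\circ$.

Apply Proposition \ref{prop:expansion} with $L=2$ to $T$ and $T^\circ$. By Lemma \ref{lem:diagram}, $\Psi_2=1+O(n^{-1}+n^{-1/2}\norm\delta_2+\norm\delta_2^3)$. We also have $Z(zK)\le Z(zU/n)$ and $\cE\ge z^2\norm\delta_2^2$. So $\Phi(T)\ge\Phi(T^\circ)$ and Lemma \ref{lem:apriori} force $\norm\delta_2^2=O(1/n)$.

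Now take $L=7$. We claim that the diagrams with $j+\ell\ge4$ contribute $O(n^{-2})$. This follows from Lemma \ref{lem:diagram} when $j+\ell-\ell'\ge4$. The only other such diagrams are stars with three leaves, which contribute $\frac13\sum_x(\xi_x^3+\zeta_x^3)$. The entries of $\xi+\zeta=2zM(I+M^2)^{-1}\delta$ are $O(1/n)$, and $\norm\xi_2^2+\norm\zeta_2^2=O(1/n)$. This proves the claim.

By \eqref{eq:tadpole}, the tadpoles contribute $\tO(n^{-2}+n^{-1/2}\Delta)$. Label $T$ as in Proposition \ref{prop:stability}(c). Then $T$ and $T^\circ$ differ on at most $|F|+n/2=O(n^2\sqrt\cD+n)$ pairs. If $H$ has no leaves, reversing one pair changes $t(H)$ by $\tO(n^{-2})$. Altogether,
\[
\Psi_7(T)-\Psi_7(T^\circ)=\tO\big(n^{-2}+n^{-1}\sqrt\cD+n^{-1/2}\cD\big).
\]
By Proposition \ref{prop:stability}(a) and \eqref{eq:E}, the value of $\log Z(M)-\cE$ for $T^\circ$ exceeds that for $T$ by at least $c(\cD+\norm y_2^2)-O(n^{-3})$. Since $\Phi(T)\ge\Phi(T^\circ)$, we conclude that
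\[
\cD+\norm y_2^2=\tO\big(n^{-2}+n^{-1}\sqrt\cD+n^{-1/2}\cD\big),
\]
and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:odd}}\label{sec:odd}

Theorem \ref{thm:odd} is the odd case of the following statement, which holds for both parities.

\begin{proposition}\label{prop:circular}
For sufficiently large $n$, every extremal tournament is circular.
\end{proposition}

We need two lemmas. The first says that reversing a short pair has an unusually small effect on the leafless terms.

\begin{lemma}\label{lem:reverse}
Let $H$ in \eqref{eq:sub} have no leaves. Suppose that every row of $S$ differs from the same row of $S^0$ in at most $d$ places, where $d\ge1$. Then reversing a pair $uv$ changes $t(H)$ by $\tO((\len(uv)+d)/n^3)$.
\end{lemma}

\begin{proof}
Only maps whose image contains $u$ and $v$ are affected. The non-injective ones form a fraction $\tO(n^{-3})$ of all maps. On injective maps, loops give zero and parallel edges cancel in pairs. So we may assume that $H$ is simple. Up to $\tO(n^{-3})$, the change is
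\[
-2S_{uv}\,n^{-2}\sum_{ab\in E(H)}\big(f_{ab}(u,v)-f_{ab}(v,u)\big),
\]
where $f_{ab}(u,v)$ is the average of the product over $H-ab$, with $a\mapsto u$ and $b\mapsto v$. Every edge of $H-ab$ has a free end, so replacing $S$ by $S^0$ changes $f_{ab}$ by $\tO(d/n)$. After this replacement, $f_{ab}(u,v)=f(v-u)$ for a function $f$ on $\Z/n\Z$. Consecutive rows of $S^0$ differ in $O(1)$ places, so $|f(i+1)-f(i)|=\tO(1/n)$. Finally, $v-u$ and $u-v$ are at distance $\len(uv)$.
\end{proof}

The second lemma repairs a tournament while keeping almost all of its scores.

\begin{lemma}\label{lem:repair}
For every labeled tournament $T$ there is a circular tournament $T'$ on the same vertices with the following properties.
\begin{enumerate}
\item[(a)] $T$ and $T'$ differ on $O(W)$ pairs, each of which lies in $F$ or has length at most $2n^{9/10}$.
\item[(b)] Their scores differ at $O(\cI+Wn^{-9/10})$ vertices.
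\end{enumerate}
\end{lemma}

\begin{proof}
For odd $n$, reverse the pairs in $F$. Let $n$ be even, and call each antipodal pair a \emph{class}. Length is a metric on the classes. Regard the edges of $T$ in $F$ as a directed multigraph on the classes. At the class $\{u,u+n/2\}$, its out-degree minus its in-degree is $\mu=(\sigma_u+\sigma_{u+n/2})/2$. Decompose this multigraph into cycles and into paths that run from classes with $\mu>0$ to classes with $\mu<0$. The distances between the ends of these paths sum to at most $W$.

Call a path \emph{good} if its ends are at distance at most $n^{9/10}$ and all four vertices in its end classes have score $\pm1$. There are $O(\cI+Wn^{-9/10})$ other paths. A good path runs from a class with scores $(1,1)$ to a class with scores $(-1,-1)$, and no other path starts or ends at these classes. For each good path, exchange the label of one vertex in its first class with that of the nearer vertex in its last class.

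Let $T'$ follow $S^0$ in the new labels. Orient each new antipodal pair from the vertex with larger score in $T$ to the other, breaking ties arbitrarily. The scores of $T$ and $T'$ agree on every new class whose scores in $T$ are $1$ and $-1$. Any other class contains a score of modulus at least $3$, or is an end of a path that is not good. This proves (b).

Suppose the label of $u$ moves by $a_u$. Then $\sum a_u\le W$ and $a_u\le n^{9/10}/2$. The entry of $S^0$ at a pair $uv$ can change only if $a_u+a_v>0$ and $\len(uv)\le2(a_u+a_v)$, and there are $O(W)$ such pairs. Any other pair outside $F$ on which $T$ and $T'$ differ is antipodal in both labelings. One of its vertices meets $F$, since otherwise its orientation would determine both scores and would be kept. This proves (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circular}]
Let $T$ be extremal and labeled as in Proposition \ref{prop:stability}(c), and suppose that $F\ne\emptyset$. Then $\cD\ge cn^{-3}$. By Proposition \ref{prop:rough}, $\cD=\tO(n^{-2})$. Hence $W=\tO(n)$, $\norm\sigma_\infty=\tO(1)$, and all degrees in $F$ are $\tO(\sqrt n)$.

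We first bound $y=K\delta$. If $u$ and $v$ are within $n^{2/3}$ of each other in $\Z/n\Z$, then their rows in $S$ differ in $O(n^{2/3})$ places, so $|y_u-y_v|=\tO(n^{-4/3})$. Since $\norm y_2^2=\tO(n^{-2})$, it follows that
\begin{equation}\label{eq:yinf}
\norm y_\infty=\tO(n^{-4/3}).
\end{equation}

Take $T'$ from Lemma \ref{lem:repair}, and mark its quantities with primes. The two tournaments differ on $O(n^3\cD)$ pairs, of which $O(n^{9/10})$ are at any one vertex. Also $\norm{\sigma'-\sigma}_1=\tO(n^{21/10}\cD)$. We compare the terms of the expansion in turn.

\emph{Terms with $j+\ell\ge4$.} Regard $t(H)$ as a function of $S$ and $\sigma$ separately. It changes by $\tO(n^{-2})$ for each reversed pair, and by $\tO(\norm{\sigma'-\sigma}_1/n)$ when $\sigma$ is replaced by $\sigma'$. These terms carry a factor of at most $n^{-2}$, so they change by $\tO(n^{-9/10}\cD)$.

\emph{Leafless terms with $j=2$.} Reverse the pairs one at a time and apply Lemma \ref{lem:reverse} with $d=O(n^{9/10})$. The total change is $\tO(n^{-1}\cdot Wn^{9/10}\cdot n^{-3})=\tO(n^{-1/10}\cD)$.

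\emph{The form $\cE$ and the tadpoles.} Write $y'-y=y_1+y_2$, where $y_1=(K'-K)\delta'$ and $y_2=K(\delta'-\delta)$. Then
\begin{align*}
\norm{y_1}_1&=O(n\cD),&\norm{y_1}_\infty&=O(n^{-11/10}),\\
\norm{y_2}_1&=\tO(n^{11/10}\cD),&\norm{y_2}_\infty&=\tO(n^{-19/10}).
\end{align*}
So $\norm{y'-y}_2^2=\tO(n^{-1/10}\cD)$. Neither $K$ nor $K'$ increases the $\ell_\infty$ norm. For $0\le i\le\log^2n$, the estimate \eqref{eq:yinf} therefore gives
\begin{align*}
|y'^TK'^iy'-y^TK^iy|&\le\norm{y'-y}_2^2+2\norm{y'-y}_1\norm y_\infty+i\norm y_\infty^2\sum_{u,v}|K'_{uv}-K_{uv}|\\
&=\tO(n^{-1/10}\cD).
\end{align*}
Moreover, $\norm\delta_2^2-\norm{\delta'}_2^2=\cI/n^2$. By \eqref{eq:tadpole}, the tadpoles change by $\tO(\cD/n)$. Expanding \eqref{eq:E} in powers of $K$ gives $\cE-\cE'=z^2\cI/n^2+\tO(n^{-1/10}\cD)$.

Combine these estimates with Proposition \ref{prop:stability}(a). Passing from $T$ to $T'$ increases $\log(Z(M)e^{-\cE}\Psi_7)$ by at least
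\[
c\Delta+z^2\cI/n^2-\tO(n^{-1/10}\cD)-O(n^{-4})\ge c'\cD
\]
for a constant $c'>0$. As $\cD\ge cn^{-3}$, Proposition \ref{prop:expansion} gives $\Phi(T')>\Phi(T)$, a contradiction.
\end{proof}

\section{Thue--Morse blocks}\label{sec:blocks}

In this section $r\ge1$, $2^r$ divides $n$, and $3^r\le20n$. Put $b=n/2^r$, so that $b\ge n^{1/3}$ and $2^{r+1}\le n^{2/3}$. All estimates are uniform in $r$. A word of level $r$ has the form $s=(\eta_1\tau_r,\dots,\eta_b\tau_r)$ with $\eta\in\{\pm1\}^b$, and we write $\Phi(\eta)=\Phi(T(s))$. Extend $\eta$ by $\eta_{j+b}=-\eta_j$, and define the \emph{heights}
\[
H_j=\eta_j+\eta_{j-1}+\dots+\eta_{j-b+1}.
\]
A \emph{swap} at $j$, allowed when $\eta_j\ne\eta_{j+1}$, negates $\eta_l$ for $l\equiv j,j+1\pmod b$. Let $R_m$ be the $b\times b$ matrix with entries $\sin(m(1-2|j-l|/b))$, and put
\[
\lambda=\frac{9^r}{96n^2\cos^21},\qquad\cF(\eta)=\eta^T(R_1-\lambda R_3)\eta.
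\]
The quantities $\Phi$, $\cF$ and $\norm H_\infty$ are invariant under rotation of $\eta$.

\begin{proposition}\label{prop:swap}
There is $\Gamma=\Gamma(n,r)>0$ such that, whenever $\eta'$ is obtained from $\eta$ by a swap,
\[
\Phi(\eta')-\Phi(\eta)=\Gamma\Big(\cF(\eta)-\cF(\eta')+o\big(\norm H_\infty/b\big)\Big).
\]
\end{proposition}

We use Proposition \ref{prop:expansion} with $L=\lfloor\log^2n\rfloor$, and write $\Psi=\Psi_L$ and $\Lambda=\log^5n$.

\subsection{The edge matrices}
We have $U=(I+\Sigma)(I-\Sigma)^{-1}$, where $\Sigma$ is the signed cyclic shift, with $\Sigma^n=-I$. For $q=(1+w)/(1-w)$, summing a geometric series gives
\[
((I-wU)^{-1})_{xy}=\frac{2w}{1-w^2}\cdot\frac{q^{y-x}}{1+q^n}\qquad(x<y).
\]
For $x>y$ the entry is $-q^n$ times the same expression, and the diagonal is constant. For $T(s)$, each edge matrix has entries $s_xs_yg(x,y)$, where $g$ is the same matrix for $U$. The value of a diagram is therefore
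\[
\sum_{(x_v)}\prod_vs_{x_v}^{d_v}\prod_eg_e,
\]
where leaves count as vertices of degree $1$.

Take $w=z/n$. The factors $q^{y-x}$ cancel around each cycle of cyclic edges. So on those edges we may replace $g$ by a function of size $O(1/n)$ that depends only on the sign of $y-x$. Next take $w=iz/n$, and put
\[
\alpha=2\arctan\frac zn\sim\frac2n,\qquad\gamma=\frac{z/n}{(1+z^2/n^2)\cos(n\alpha/2)}\sim\frac1{n\cos1}.
\]
Note that $(I-iM)^{-1}=(I+iM)(I+M^2)^{-1}$. Let $\chi(X)=1$ and $\chi(Y)=i$. A Gaussian edge from a factor $V\in\{X,Y\}$ at $x$ to a factor $V'$ at $y>x$ then carries
\begin{equation}\label{eq:kernel}
g_{VV'}(x,y)=\re\Big(i\gamma\,\chi(V)\overline{\chi(V')}\,e^{i\alpha(n/2+x-y)}\Big).
\end{equation}
Thus an edge with ends at $x<y$ carries a sum of at most two terms $c\,e^{i\alpha\omega(x-y)}$ with $c=O(1/n)$. Here $\omega=\pm1$ for a Gaussian edge and $\omega=0$ for a cyclic edge. We call a choice of term a \emph{phase} for the edge. It assigns $\omega$ to the left end and $-\omega$ to the right end.

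\subsection{One block}
A \emph{piece} is a connected set $A$ of vertices of a diagram, together with phases for the edges leaving $A$. Let $e(A)$ be the number of edges inside $A$, and $\partial(A)$ the number leaving it. The piece is \emph{odd} or \emph{even} according to the parity of $\partial(A)$. Let $\omega_v$ be the sum of the numbers assigned at $v$ by the edges leaving $A$. Put
\[
\omega(A)=\sum_{v\in A}\omega_v,\qquad\nu(A)=\sum_{v\in A}\Big\lfloor\frac{d_v-1}2\Big\rfloor,\qquad w(A)=\max\{|\omega(A)|,2\nu(A)\}.
\]
A piece with $\nu(A)=0$ is a single leaf, and so is odd. By connectivity, $\partial(A)\le2+\sum_{v\in A}(d_v-2)\le2\nu(A)+2$. Hence an odd piece has $1\le w(A)\le2\nu(A)+1$. Define
\[
f_k(A)=n^{-\partial(A)/2}\sum_{x\in\{1,\dots,2^k\}^A}\ \prod_{v\in A}\tau_k(x_v)^{d_v}e^{i\alpha\omega_vx_v}\prod_{e\subseteq A}g_e.
\]
Translating the block by $p$ multiplies this sum by $e^{i\alpha\omega(A)p}$. Negating the block multiplies it by $(-1)^{\partial(A)}$. Let $\kappa_k=\prod_{0\le i<k}(2^i\alpha)$ and
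\[
\beta_k(A)=\begin{cases}n^{-\nu(A)-1/2}\,w(A)^k\kappa_k&\text{if $A$ is odd},\\ n^{-\nu(A)-1}\,2^k&\text{if $A$ is even}.\end{cases}
\]

\begin{lemma}\label{lem:oneblock}
For $k\le r+1$ and every piece of a diagram in $\Psi$, we have $|f_k(A)|\le C\Lambda^{e(A)}\beta_k(A)$.
\end{lemma}

\begin{proof}
We prove the bound with $(1+1/\log n)^k=O(1)$ in place of $C$, by induction on $k$. For $k=0$, we have $|f_0(A)|\le C^{e(A)}n^{-\sum d_v/2}$. The sum $\sum d_v/2$ is at least $\nu(A)+1/2$, and at least $\nu(A)+1$ if $A$ is even. This gives the base case.

Now use $\tau_{k+1}=(\tau_k,-\tau_k)$. The terms with all of $A$ in one half sum to
\[
f_k(A)\big(1+(-1)^{\partial(A)}e^{i\alpha\omega(A)2^k}\big).
\]
The last factor has modulus at most $2$, and at most $w(A)2^k\alpha$ if $A$ is odd. In each case this is $\beta_{k+1}(A)/\beta_k(A)$.

In the remaining terms, some $m\ge1$ edges of $A$ join the two halves. As $A$ is connected, these edges determine the split up to exchanging the halves. After choosing their phases, the sum factors over the at most $m+1$ components $A_i$ in the two halves. Each cut edge gives a factor $O(1/n)$, which supplies the normalizations at its two ends. We claim that
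\begin{equation}\label{eq:beta}
\prod_i\beta_k(A_i)\le\beta_{k+1}(A).
\end{equation}
Since $2^k\le n^{2/3}$ and $w(A_i)=\tO(1)$, we have $w(A_i)^k\kappa_k\le1$. So any nonempty family of these pieces with an even number of odd members has product at most $n^{-\sum\nu(A_i)}2^k/n$. This proves \eqref{eq:beta} for even $A$.

Suppose $A$ is odd. As it has more than one vertex, $\nu(A)\ge1$. Some odd piece $A_1$ has $\nu(A_1)<\nu(A)$, because either there are at least three odd pieces, or there is an even piece, which has $\nu\ge1$. Then $w(A_1)\le w(A)$. Apply the previous bound to the other pieces and use $1/n\le\alpha$. This proves \eqref{eq:beta}.

As $e(A)\le3\log^2n$, the terms that split $A$ contribute at most
\[
\Lambda^{e(A)}\beta_{k+1}(A)\sum_{m\ge1}2\binom{e(A)}m\Big(\frac C\Lambda\Big)^m\le\frac{\Lambda^{e(A)}\beta_{k+1}(A)}{\log n}.
\]
This completes the induction.
\end{proof}

\subsection{Two blocks}
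Let $B$ and $B'$ be disjoint intervals, with $B$ on the left. Suppose $s$ equals $\epsilon\tau_k$ on $B$ and $\epsilon'\tau_{k'}$ on $B'$, where $k,k'\in\{r,r+1\}$, and the rest of $s$ is a fixed sequence of blocks $\pm\tau_r$. Any function of $s$ is then a combination of $1$, $\epsilon$, $\epsilon'$ and $\epsilon\epsilon'$. Put $\hat\tau_B(\theta)=\sum_{x\in B}\epsilon s_xe^{i\theta x}$, and similarly for $B'$. For $m\in\{1,3\}$, Prouhet's product formula gives
\begin{equation}\label{eq:prouhet}
|\hat\tau_B(m\alpha)|=\prod_{0\le p<k}|1-e^{im\alpha2^p}|=(1+o(1))m^k\kappa_k.
\end{equation}
Let $\cB_m=\im\big(e^{imn\alpha/2}\hat\tau_B(m\alpha)\overline{\hat\tau_{B'}(m\alpha)}\big)$.

\begin{lemma}\label{lem:twoblock}
The coefficient of $\epsilon\epsilon'$ in $\cE$ is $2\gamma\cB_1$. The coefficient of $\epsilon\epsilon'$ in $\Psi$ is $\gamma^3\cB_3/48+o(\kappa_k\kappa_{k'}/n)$.
\end{lemma}

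\begin{proof}
The first statement follows from \eqref{eq:kernel}, since $\cE=-\sum_{x,y}s_xs_yg_{XX}(x,y)$.

For the second, take a nonempty diagram with $e$ edges, and let $\nu\ge1$ be the sum of $\lfloor(d_v-1)/2\rfloor$ over all its vertices. Then $e\le4\nu$ and $j\le2\nu$. By Lemma \ref{lem:diagram}, the coefficients of the diagrams with a given $\nu$ have total modulus at most $\Lambda^\nu$.

Assign the vertices to blocks, split the vertices in each block into components, and choose phases for the edges between blocks. The sum over positions then factors over pieces. There are at most $C^e$ ways to choose the partition into pieces and the phases. A term contributes to the coefficient of $\epsilon\epsilon'$ only if it has an odd piece $A$ in $B$ and an odd piece $A'$ in $B'$. Fix these two pieces, and sum the bound $\beta$ of every other piece $A''$ over all blocks. If $A''$ is even, the sum is $n^{-\nu(A'')}$. If $A''$ is odd, it is at most
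\[
n^{-\nu(A'')-1/2}\,b\,w(A'')\alpha\le n^{-\nu(A'')-1/3},
\]
because all blocks have level at least $1$.

Call $A$ \emph{critical} if $\nu(A)=1$ and $|\omega(A)|=3$. Since $3^k\le60n$, a critical piece has $n^{-\nu(A)}w(A)^k=O(1)$. Otherwise $n^{-\nu(A)}w(A)^k\le n^{-\nu(A)/4}$, because $\log_32<3/4$ and $\log_3(2p+1)\le0.74p$ for $p\ge2$. The same holds for $A'$. Suppose that $p$ of the two pieces $A,A'$ are critical, and that there are $p'$ further odd pieces. By Lemma \ref{lem:oneblock}, the contribution is at most
\[
(C\Lambda)^e\,\frac{\kappa_k\kappa_{k'}}n\,n^{-(\nu-p)/4-p'/3}.
\]
Unless $\nu=p$ and $p'=0$, the last factor is at most $n^{-\nu/12}$. Summing over $\nu\ge1$, all such terms contribute $o(\kappa_k\kappa_{k'}/n)$.

In the remaining terms, $A$ and $A'$ are the only pieces. One of them is critical, so three edges join them. Then neither is a leaf, and both are critical. Hence each is either a plain vertex of degree $3$, or a plain vertex of degree $4$ with a leaf in the same block. The three joining edges are Gaussian and have the same phase.

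We evaluate these terms. They come from the monomials $\frac13X_x^3-\frac14X_x^4$ of $\cV$, where one factor in the second monomial is joined to a leaf, and from the same monomials in $Y$. For $x\in B$, put
\[
\xi^B_x=\sum_{y\in B}(g_{XX}+g_{XY})(x,y)\,\epsilon s_y,\qquad\zeta^B_x=\sum_{y\in B}(g_{YX}+g_{YY})(x,y)\,\epsilon s_y.
\]
Since $\chi(Y)^3=-i$, the relevant amplitude of $B$ is
\[
a_B=\sum_{x\in B}e^{3i\alpha x}\Big[\big(\tfrac13\epsilon s_x-\xi^B_x\big)-i\big(\tfrac13\epsilon s_x-\zeta^B_x\big)\Big].
\]
There are $3!$ ways to pair the joining edges. By \eqref{eq:kernel}, the remaining terms sum to
\begin{equation}\label{eq:theta}
3!\cdot2\re\Big(\Big(\frac{i\gamma}2\Big)^3e^{3in\alpha/2}a_B\overline{a_{B'}}\Big)=\frac32\gamma^3\im\big(e^{3in\alpha/2}a_B\overline{a_{B'}}\big).
\end{equation}

Let $u=\alpha(n/2-|x-y|)$. The kernel $(g_{XX}+g_{XY})(x,y)$ is $\gamma(\cos u-\sin u)$ for $x<y$, and $-\gamma(\cos u+\sin u)$ for $x>y$. On the diagonal it is a constant of size $O(1/n)$. Summing geometric series on the two sides of $y\in B$ gives
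\[
\sum_{x\in B}e^{3i\alpha x}(g_{XX}+g_{XY})(x,y)=c_0e^{3i\alpha y}+c_1e^{i\alpha y}+c_2e^{-i\alpha y},
\]
where $c_0,c_1,c_2$ do not depend on $y$, the last two are $O(1)$, and
\[
c_0=\frac\gamma{2i\alpha}\Big[e^i\Big(\frac{1+i}4+\frac{1-i}2\Big)+e^{-i}\Big(\frac{1-i}2+\frac{1+i}4\Big)\Big]+o(1)=\frac{-1-3i}8+o(1).
\]
The kernel in $\zeta^B$ is the mirror image of this one, so it gives $\bar c_0$ in place of $c_0$. Now
\[
\frac{1-i}3-\frac{-1-3i}8+i\,\frac{-1+3i}8=\frac{1-i}{12}.
\]
By \eqref{eq:prouhet}, $a_B=(\frac{1-i}{12}+o(1))\hat\tau_B(3\alpha)+O(\kappa_k)$, and likewise for $B'$. Substitute this into \eqref{eq:theta}. As $3^k,3^{k'}=O(n)$, the result is $\gamma^3\cB_3/48+o(\kappa_k\kappa_{k'}/n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:swap}]
Keep the setting of Lemma \ref{lem:twoblock}, and let $\rho_m$ be the coefficient of $\epsilon\epsilon'$ in $\eta^TR_m\eta$. If $B$ begins with the $j$th block of level $r$, then $\hat\tau_B(m\alpha)$ is the transform of $\tau_r$ times $e^{im\alpha2^r(j-1)}(1-e^{im\alpha2^r})^{k-r}$. We have $\alpha2^r\sim2/b$ and $n\alpha/2\to1$. So \eqref{eq:prouhet} gives
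\[
2\cB_m=m^{2r}\kappa_r^2\big(\rho_m+o(b^{2r-k-k'})\big),\qquad\rho_m=O(b^{2r-k-k'}).
\]
Also $\kappa_{r+1}\sim2\kappa_r/b$ and $\gamma^29^r/96\sim\lambda=O(1)$. By Lemma \ref{lem:twoblock}, the coefficient of $\epsilon\epsilon'$ in
\[
\cR=-\cE+\Psi+\gamma\kappa_r^2\cF
\]
is therefore $o(\gamma\kappa_r^2b^{2r-k-k'})$.

After a rotation, the given swap exchanges $\eta_{b-1}$ and $\eta_b$. Let $D(\bar\eta)$ be the change in $\cR$ that it causes, as a function of $\bar\eta=(\eta_1,\dots,\eta_{b-2})$. A swap negates a block of level $r+1$. So negating one letter of $\bar\eta$ changes $D$ by $o(\gamma\kappa_r^2/b)$, and a swap inside $\bar\eta$ changes it by $o(\gamma\kappa_r^2/b^2)$.

The partial sums of $\bar\eta$ are at most $\norm H_\infty$ in modulus. We can thus turn $\bar\eta$ into $-\bar\eta$ by first negating $O(\norm H_\infty)$ letters to correct the total, and then making $O(b\norm H_\infty)$ swaps. Since $\cR$ is an even function of $\eta$, we have $D(-\bar\eta)=-D(\bar\eta)$. It follows that
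\[
\cR(\eta')-\cR(\eta)=o(\gamma\kappa_r^2\norm H_\infty/b).
\]
The same argument shows that the swap changes each of $\cE$, $\Psi$ and $\gamma\kappa_r^2\cF$ by $O(\gamma\kappa_r^2\norm H_\infty/b)$. Both $e^{-\cE}$ and $\Psi$ are $1+O(1/n)$. So $e^{-\cE}\Psi$ changes by
\[
\gamma\kappa_r^2\Big(\cF(\eta)-\cF(\eta')+o(\norm H_\infty/b)\Big).
\]

The factor $Z(M)$ does not depend on $\eta$. Let $\Gamma$ be the value of $Z(M)\gamma\kappa_r^2$ at $z=1$. As $r=O(\log n)$, its value anywhere on $\cA$ is $(1+o(1))\Gamma$. Finally, $\Gamma/b\ge e^{-C\log^2n}$, while the error in Proposition \ref{prop:expansion} is $O(e^{-c\log^3n})$.
\end{proof}

\section{Proof of Theorem \ref{thm:even}}\label{sec:even}

It remains to minimize $\cF$. We keep the notation of Section \ref{sec:blocks}, and put $h_j=(H_j+H_{j-1})/2$ for $1\le j\le b$. Note that $H_j-H_{j-1}=2\eta_j$, $H_{j+b}=-H_j$ and $H_j\equiv b\pmod2$. Let $\varrho=3^r/(c_*n)$.

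\begin{lemma}\label{lem:form}
We have $b\cF(\eta)=c_0+\mu\norm h_2^2+h^TQh$, where $c_0$ does not depend on $\eta$ and $\cos1\le\mu=O(1)$. The symmetric matrix $Q$ has entries $O(1/b)$, and each of its rows has total variation $O(1/b)$. On the span of the vectors $(e^{\pm i\pi j/b})_j$, the matrices $Q$ and $\mu I+Q$ act as the scalars
\[
\frac{4\cos1}{\pi^2-4}(1-9\varrho^2)+o(1)\qquad\text{and}\qquad\frac{\pi^2\cos1}{\pi^2-4}(1-\varrho^2)+o(1).
\]
All other eigenvalues of $Q$ are positive.
\end{lemma}

\begin{proof}
Let $\beta=2m/b$, and extend the kernel $p(j)=\sin(m-\beta|j|)$ of $R_m$ by $p(j+b)=-p(j)$. Then $p(j)\cos\beta-\frac12(p(j+1)+p(j-1))$ equals $\sin\beta\cos m$ at $j=0$, and vanishes for $0<j<b$. So for $e^{ib\theta}=-1$, the vector $(e^{i\theta j})_j$ is an eigenvector of $R_m$, with eigenvalue
\[
\frac{\sin\beta\cos m}{\cos\beta-\cos\theta}.
\]
In this basis, the coordinates of $h$ are $|\cot(\theta/2)|$ times those of $\eta$ in modulus. We have $\norm\eta_2^2=b$ and
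\[
\frac{\sin\beta}{\cos\beta-\cos\theta}=\tan\frac\beta2+\cot^2\frac\theta2\Big(\tan\frac\beta2+\tan^2\frac\beta2\cdot\frac{\sin\beta}{\cos\beta-\cos\theta}\Big).
\]
This gives the stated formula, with
\[
\mu=b\tan\tfrac1b\,\cos1-\lambda b\tan\tfrac3b\,\cos3,\qquad Q=b\tan^2\tfrac1b\,R_1-\lambda b\tan^2\tfrac3b\,R_3.
\]
If $3\pi/b\le|\theta|\le\pi$, then $\cos\beta>\cos\theta$ for $m=1,3$. The eigenvalue of $Q$ is then positive, since $\cos1>0>\cos3$. At $\theta=\pm\pi/b$ it is
\[
\frac{4\cos1}{\pi^2-4}-\frac{108\lambda|\cos3|}{36-\pi^2}+o(1).
\]
The definitions of $\lambda$ and $c_*$ give $\lambda=\varrho^2\frac{(36-\pi^2)\cos1}{3(\pi^2-4)|\cos3|}$, and both scalars follow.
\end{proof}

Let $\eta^*$ be the sequence of signs of the blocks of level $r$ in the word of $\Theta_n$, and let $h^*$ be its vector $h$. If $b$ is odd, then $\eta^*$ alternates and $h^*=0$. If $b$ is even, then $h^*$ lists the signs of the blocks of level $r+1$, each twice. In that case $\norm{h^*}_2^2=b$, and the partial sums of $h^*$ are bounded, so $h^{*T}Qh^*=O(1)$ by partial summation.

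\begin{lemma}\label{lem:compare}
For every $\eta$,
\[
\frac b\Gamma\big(\Phi(\eta^*)-\Phi(\eta)\big)=b\cF(\eta)-b\cF(\eta^*)+o(\norm h_2^2).
\]
\end{lemma}

\begin{proof}
If $H_j=\norm H_\infty$, then $\eta_j=1$ and $\eta_{j+1}=-1$. The swap at $j$ lowers $H_j$ by $4$ and lowers $h_j$ and $h_{j+1}$ by $2$. So it reduces $\norm h_2^2$ by $8(\norm H_\infty-2)$. Make such swaps as long as $\norm H_\infty\ge3$. The sum of $\norm H_\infty$ over these steps is at most the initial value of $\norm h_2^2$. By Proposition \ref{prop:swap}, their errors sum to $o(\norm h_2^2)$.

We end with $\norm H_\infty\le2$. If $b$ is odd, the word is now $\pm\eta^*$. If $b$ is even, every second height is zero, so after a rotation the word consists of pairs $({+}{-})$ and $({-}{+})$. At most $b/2$ further swaps, all with $\norm H_\infty=2$, turn it into $\eta^*$. Their errors sum to $o(b)$. This is $o(\norm h_2^2)$, because every $h_j$ is odd when $b$ is even.
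\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
We may assume $\varepsilon\le1$.

(iii) The case $r=1$ is Proposition \ref{prop:circular}. Suppose that $r<a$, that $3^{r+1}\le(c_*-\varepsilon)n$, and that an extremal tournament is given by a word $\eta$ of level $r$. Then $b$ is even, and $Q$ is positive definite by Lemma \ref{lem:form}. Lemma \ref{lem:compare} gives
\[
\mu(\norm h_2^2-b)+h^TQh\le o(\norm h_2^2).
\]
Hence $\norm h_2^2=O(b)$ and $h^TQh=o(b)$. By Cauchy--Schwarz, $(Qh)_j^2\le Q_{jj}\,h^TQh=o(1)$ for all $j$.

If $\norm H_\infty\ge4$, a swap at a maximum of $H$ therefore reduces $b\cF$ by $8\mu(\norm H_\infty-2)+o(1)$. By Proposition \ref{prop:swap} it increases $\Phi$, a contradiction. So $\norm H_\infty=2$, and a rotation of the word has level $r+1$. The estimates are uniform in $r$, so (iii) follows by induction.

(i) By (iii), an extremal tournament is given by a word $\eta$ of level $r=a$, and $b$ is odd. By Lemma \ref{lem:form}, the eigenvalues of $\mu I+Q$ are at least some $c_\varepsilon>0$. Lemma \ref{lem:compare} gives $c_\varepsilon\norm h_2^2\le o(\norm h_2^2)$. So $h=0$, which means that $\eta=\pm\eta^*$.

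(ii) Let $r$ be the least integer with $3^r\ge(c_*+\varepsilon)n$. Then $1\le r\le a$ and $3^r\le20n$. Choose $\eta_1,\dots,\eta_b$ greedily, so that their partial sums stay within $1$ of those of $\cos(\pi j/b)$. Then $h_j=\frac{2b}\pi\sin(\pi j/b)+O(1)$, and $\norm h_2^2$ has order $b^3$. Since $\varrho\ge1+\varepsilon/c_*$, Lemma \ref{lem:form} gives
\[
b\cF(\eta)-b\cF(\eta^*)\le-c_\varepsilon\norm h_2^2
\]
for some $c_\varepsilon>0$. By Lemma \ref{lem:compare}, $\Phi(\eta)>\Phi(\eta^*)=\Phi(\Theta_n)$.
\end{proof}

\end{document}
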